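\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[linesnumbered,lined,boxed]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\List}{\mathcal{L}}
\newcommand{\IPO}{\mathsf{InnerProducts}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\title{Locally Private $k$-Means Clustering in Every Norm\\ and Every Metric Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n$ points in $d$-dimensional Euclidean space, locally private $k$-means admits a constant multiplicative approximation with additive error about $k^{1+a}\sqrt{dn}$, for any $a>0$. We characterize the approximation that is possible in an arbitrary finite metric space. We introduce a spectral invariant of the space and show that it governs, up to constant factors and a polynomial change in $k$, the best approximation compatible with additive error $\mathrm{poly}(k)\sqrt n$. The upper bound is a pure differentially private protocol whose error is nearly linear in $k$. The lower bound holds for fully interactive protocols with approximate privacy. Consequently, in any metric space, a polynomial dependence on $k$ can be improved to $k^{1+a}$ at a constant cost in the approximation. We then bound the invariant for \emph{every} $d$-dimensional norm. This gives a $k$-means approximation of $O(\log\log kd)^2$ with additive error within a factor $(kd)^a\,\mathrm{polylog}\,n$ of optimal, where reducing to the Euclidean case gives approximation $O(d)$. For general $N$-point metrics, the optimal additive error at a large approximation factor $\gamma$ is $k\,N^{\Theta(1/\sqrt\gamma)}\sqrt n$, up to logarithmic factors. All results also cover $k$-median.
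\end{abstract}

\section{Introduction}

Given points $D=(x_1,\dots,x_n)$ in a metric space $(X,\rho)$, we seek a set $S$ of $k$ centers that minimizes $f_D(S)=\sum_i\rho(x_i,S)^z$. The case $z=2$ is $k$-means and the case $z=1$ is $k$-median. Throughout, $z\in\{1,2\}$.

Under local differential privacy (LDP) \cite{KLN11}, each point stays with its owner, and the server sees only randomized replies. Guarantees then take the form $f_D(S)\le\gamma\,\OPT+E$. We call $\gamma$ the \emph{ratio} and $E$ the \emph{additive error}. Already on a bounded interval, $E$ must be $\Omega(\sqrt n)$ \cite{Ste20}.

\paragraph{Recent work on LDP $k$-means.} Nissim and Stemmer \cite{NS18}, Kaplan and Stemmer \cite{KS18} and Stemmer \cite{Ste20} used locality sensitive hashing (LSH) to bring the ratio down to a constant and the error down to $n^{1/2+a}$. Chaturvedi, Jones and Nguy\~{\^e}n \cite{CJN21} obtained a constant ratio with error about $k^{1+a}\sqrt{dn}$. They also gave a one-round protocol with nearly the non-private ratio and error $k^{O(1)}\sqrt{dn}$, as did Chang, Ghazi, Kumar and Manurangsi \cite{CGKM21}. Dupr\'e la Tour, Henzinger and Saulpic \cite{DHS24} unified and extended the one-round results.

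All of these protocols are Euclidean. They need hash families or dimension reduction, which a general norm does not provide. With a trusted curator the geometry hardly matters: every $N$-point metric admits a constant ratio with error $\mathrm{poly}(k,\log N)$ \cite{GLM10,JNN21}. We are not aware of a corresponding theory for the local model, and so we ask:
\begin{center}
\textbf{In which spaces is locally private clustering possible with error $\mathrm{poly}(k)\sqrt n$,\\ with what ratio, and when can the dependence on $k$ be made nearly linear?}
\end{center}

\begin{table}[ht]
\centering
\caption{Comparison of LDP algorithms for $k$-means}
\begin{tabular}{c|c|c|c}\hline
Work & Space & Ratio & Additive error\\ \hline
\cite{Ste20} & $\ell_2^d$ & $O(1)$ & $n^{1/2+a}\,k\max\{\sqrt d,\sqrt k\}$\\
\cite{CJN21,CGKM21,DHS24} & $\ell_2^d$ & nearly non-private & $k^{O(1)}\sqrt{dn}$\\
\cite{CJN21} & $\ell_2^d$ & $O(1)$ & $k^{1+a}\sqrt{dn}$\\
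\cite{CJN21} with John's theorem & any norm & $O(d)$ & $d\cdot k^{1+a}\sqrt{dn}$\\
Theorem~\ref{thm:norm} & any norm & $O(\log\log kd)^2$ & $(kd)^a\,k\sqrt{dn}$\\
Theorem~\ref{thm:norm} & $\ell_p^d$ & $O(\log 2p)^2$ & $(kd)^a\,k\sqrt{dn}$\\
Theorem~\ref{thm:finite} (tight) & $N$ points & $\gamma$ & $k\,N^{\Theta(1/\sqrt\gamma)}\sqrt n$\\ \hline
\end{tabular}

\smallskip
The domain has diameter $O(1)$ and $a>0$ is any constant. Privacy parameters and logarithms are omitted.
\end{table}

\paragraph{Technical contributions:} Our first result is that the Euclidean guarantee nearly survives in every norm.

\begin{theorem}\label{thm:norm}
Fix any norm on $\R^d$ and any $a\in(0,1]$. For data in the unit ball, there is an $\epsilon$-LDP protocol that with probability $1-1/n$ outputs $k$ centers $S$ with
\[
f_D(S)\le O\Big(\frac{\log\log(4kd)}{a}\Big)^z\,\OPT+O\Big((kd)^a\cdot\frac{k\sqrt{dn}\,\log^4n}{\epsilon}\Big).
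\]
For the $\ell_p$ norm, $\log\log(4kd)$ can be replaced by $\log(2p)$. For fixed $p$, the factor $(kd)^a$ can in addition be replaced by $O(k^a)$.
\end{theorem}

Error $\Omega(\min\{n,k\sqrt{dn}/\epsilon\})$ is unavoidable in every norm of dimension $d\gg\log k$, whatever the ratio (Proposition~\ref{prop:hh}).

Theorem~\ref{thm:norm} is an application of a general characterization. Consider a reversible random walk on $X$ whose steps have length at most $r$, and which has at most $m$ eigenvalues above $1/m$. The \emph{localization ratio} $W_X(m)$ is the least $R$ for which every such walk puts stationary mass $m^{-5}$ on some ball of radius $Rr$ (Definition~\ref{def:W}). Below, $N=|X|$ and $m_0$ is a large absolute constant.

\begin{theorem}\label{thm:upper}
Let $\diam X\le1$, $m\ge\max\{m_0,k^2\}$ and $a\in(0,1]$. Algorithm~\ref{alg:main} is $\epsilon$-LDP, and with probability $1-1/n$ it outputs $k$ centers $S$ with
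\[
f_D(S)\le O\Big(\frac{W_X(m)}{a}\Big)^z\,\OPT+O\Big(m^a\cdot\frac{k\sqrt{n\log N}\,\log^3n}{\epsilon}\Big).
\]
\end{theorem}

The matching lower bound measures error relative to the diameter of a public set $Y$ that contains the data. This is the usual normalization, and it is needed because $W_X$ takes all scales into account.

\begin{theorem}\label{thm:lower}
Let $m\ge\max\{m_0,\log N\}$, let $m<k\le m^3$, and let $B\ge1$ be an integer. Let $n\ge m^{2B+8}/\epsilon^2$ and $\delta\le10^{-6}/n$. Suppose that for every $Y\subseteq X$ some fully interactive $(\epsilon,\delta)$-LDP protocol has ratio $\gamma$ and additive error $m^B\diam(Y)^z\sqrt n/\epsilon$ on $Y$. Then
\[
\gamma\ge\Big(\frac{W_X(m)}{10(B+4)}\Big)^z .
\]
\end{theorem}

Thus ratio $O(W_X(m))^z$ is achievable for up to $\sqrt m$ clusters, and ratio $\Omega(W_X(m))^z$ is necessary for $m+1$ clusters. In particular, the near-linear dependence on $k$ found in \cite{CJN21} is available in every space where a polynomial dependence is.

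\begin{corollary}\label{cor:boost}
Let $\diam X\le1$. Suppose that for all $k$, $n$ and $Y\subseteq X$ there is a $(1,10^{-6}/n)$-LDP protocol with ratio $\gamma$ and additive error $(k\log N)^B\diam(Y)^z\sqrt n$ on $Y$, where $B\ge1$. Then for all $k$, $n$, $\epsilon$ and $a\in(0,1]$ there is an $\epsilon$-LDP protocol on $X$ with ratio $O(B/a)^z\gamma$ and additive error $O\big(k^{1+a}(\log N)^{1/2+a}\sqrt n\log^3n/\epsilon\big)$.
\end{corollary}

We also determine the worst case over all metrics. At a constant ratio, the dependence on $N$ is exponentially worse than in the central model.

\begin{theorem}\label{thm:finite}
There are constants $c,C>0$ with the following property. Let $C\le\gamma^{1/z}\le c\log N$.
\begin{enumerate}
\item Every $N$-point metric of diameter $1$ admits an $\epsilon$-LDP protocol with ratio $\gamma$ and additive error $O\big(kN^{C/\gamma^{1/z}}\sqrt{n\log N}\log^3n/\epsilon\big)$.
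\item For infinitely many $N$ there is such a metric in which, for $2\le k\le\sqrt N$ and $n\ge Ck$, every $(\epsilon,10^{-6}/n)$-LDP protocol with ratio $\gamma$ has additive error $\Omega\big(\min\{n,\,kN^{c/\gamma^{1/z}}\sqrt n/\epsilon\}\big)$.
\end{enumerate}
\end{theorem}

\paragraph{LDP $k$-means without hashing:} The server maintains a set $U$ of possible centers. If much of $U$ lies in one ball, it records the center of that ball and deletes the ball, at no privacy cost. Otherwise, the definition of $W_X$ and the minimax theorem yield a kernel that separates true centers from most of $U$. One private query then removes a constant fraction of $U$.

\paragraph{Walks in normed spaces:} The geometric part of our work is a theorem about graphs. A walk with at most $m$ non-negligible eigenvalues has a restriction, to a $1/\mathrm{poly}(m)$ fraction of its vertices, whose $J$th eigenvalue is at most $J^{-\Omega(1/\log\log m)}$ for $2\le J\le m$. After $O(\log\log m)$ steps these eigenvalues have a small sum. Such an operator contracts functions with values in any norm.

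\paragraph{What is not resolved:} Our results are information-theoretic. The protocol uses $O(\log N\log^2n)$ rounds, and each agent sends only $O(\log n)$ bits. The server, however, works with $N\times N$ matrices and enumerates $k$-subsets of a list, which for a norm takes time exponential in $d$ and $k$. In Euclidean space we recover the bound of \cite{CJN21} under pure privacy, but not its four rounds. We do not know whether the factor $\log\log(4kd)$ is needed for any norm. By Theorems~\ref{thm:upper} and~\ref{thm:lower}, this is now a question about $W_X$ alone.

\paragraph{Related work:} The closest idea is due to Andoni, Naor, Nikolov, Razenshteyn and Waingarten \cite{ANN18}. They use duality to turn nonlinear spectral gaps into data-dependent hashing, and obtain $O(\log d)$-approximate near neighbor search in every norm in the cell-probe model. The inequality behind this is Naor's, and its factor $\log d$ is sharp \cite{Nao21}. Our invariant concerns the $m$th eigenvalue instead of the second, and it produces kernels instead of partitions. Indyk \cite{Ind01} obtained a doubly logarithmic approximation for near neighbor search in $\ell_\infty$.

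Duality also underlies Feldman's characterization of statistical query complexity \cite{Fel17} and the use of factorization norms for private linear queries \cite{ENU20}. Mean estimation in general norms by statistical queries is studied in \cite{LNRW19}. Full interaction can be exponentially stronger than sequential interaction \cite{JMR20}, so we prove our lower bound directly instead of through statistical queries. Other borrowed ideas are credited where they appear.

\paragraph{Outline of paper:} Section~\ref{sec:prelim} defines the model and $W_X$. Section~\ref{sec:alg} proves Theorem~\ref{thm:upper}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}, Corollary~\ref{cor:boost} and Theorem~\ref{thm:finite}. Section~\ref{sec:norm} proves Theorem~\ref{thm:norm}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Problem definition}

Unless stated otherwise, $(X,\rho)$ is a public finite metric space with $N\ge2$ points. Balls $B(x,r)$ are closed and centered in $X$. The optimum $\OPT$ is taken over sets of at most $k$ points of $X$. We assume $0<\epsilon\le1$ and $n\ge2$. Logarithms are to base $2$.

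\begin{definition}[Local differential privacy]
Agent $i$ holds $x_i$. In each step of a protocol, the server chooses an agent based on the transcript so far, which includes all public coins. The agent replies using the transcript, its own point and its own coins. Agents may be queried any number of times, and the output is a function of the transcript. The protocol is $(\epsilon,\delta)$-LDP if the transcript laws $\Pi,\Pi'$ on any two inputs that differ in one agent satisfy $\Pi(F)\le e^\epsilon\Pi'(F)+\delta$ for all events $F$. It is $\epsilon$-LDP if $\delta=0$.
\end{definition}

Grouping the steps by agent shows that the probability of a transcript $\pi$ factors as
\begin{equation}\label{eq:product}
\Pr[\pi\mid x_1,\dots,x_n]=\prod_{i=1}^n q_i(\pi,x_i).
\end{equation}
We write sums over transcripts. For continuous messages, read densities and integrals. A protocol has \emph{ratio $\gamma\ge1$ and additive error $E$ on $Y$} if, for every $D\in Y^n$, with probability at least $2/3$ it outputs at most $k$ points $S\subseteq X$ with $f_D(S)\le\gamma\OPT+E$.

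\subsection{Walks and the localization ratio}

\begin{definition}[Walks]
A \emph{walk} on $V\subseteq X$ is a symmetric positive semidefinite matrix $\nu$, indexed by $V$, whose entries are nonnegative and sum to $1$, and whose row sums $\mu(x)$ are positive. We call $\mu(T)$ the \emph{mass} of a set $T$. The walk has \emph{step $r$} if $\nu(x,y)=0$ whenever $\rho(x,y)>r$. Its operator
\[
Ah(x)=\sum_y\frac{\nu(x,y)}{\mu(x)}h(y)
\]
is self-adjoint on $L_2(\mu)$. Its eigenvalues are $1=\lambda_1\ge\lambda_2\ge\dots\ge0$, with orthonormal eigenfunctions $\phi_1=1,\phi_2,\dots$. For $j>|V|$ we set $\lambda_j=0$ and $\phi_j=0$.
\end{definition}

Norms and inner products of functions on $V$ are taken with respect to $\mu$. The \emph{$t$th power} of a walk has operator $A^t$, the same $\mu$, and step $tr$. If $\nu(x,S)>0$ for all $x\in S$, the \emph{restriction} $\nu_S=\nu|_{S\times S}/\nu(S,S)$ is a walk with step $r$ and masses $\mu_S(x)=\nu(x,S)/\nu(S,S)$.

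\begin{definition}[Localization ratio]\label{def:W}
For an integer $m\ge m_0$, let $W_X(m)$ be the least $R\ge1$ such that, for all $r>0$, every walk with step $r$ and $\lambda_{m+1}\le1/m$ gives mass at least $m^{-5}$ to some ball of radius $Rr$.
\end{definition}

\begin{lemma}[Restrictions]\label{lem:restrict}
\leavevmode
\begin{enumerate}
\item Suppose $\nu(x,S)\ge\beta\mu(x)$ for all $x\in S$, where $\beta>0$. If $\lambda_j(\nu_S)>0$, there is a $j$-dimensional space of functions supported on $S$ on which $\ip h{Ah}\ge\beta\lambda_j(\nu_S)\|h\|_2^2$. In particular, $\lambda_j(\nu_S)\le\lambda_j(\nu)/\beta$.
\item Every $S$ with $\mu(S)\ge4/5$ has a subset $S'$ that satisfies this hypothesis with $\beta=1/4$ and has $\mu_{S'}\le10\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $h$ supported on $S$, the Rayleigh quotient in $\nu_S$ is $h^\top\nu h/\sum_x\nu(x,S)h(x)^2$. This is at most $1/\beta$ times the Rayleigh quotient in $\nu$. Part 1 follows from the Courant--Fischer theorem.

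For part 2, note that $\nu(S,S)\ge3/5$. As long as some $x$ in the current set $S'$ has $\nu(x,S')<\mu(x)/4$, delete it. Each deletion lowers $\nu(S',S')$ by less than $\mu(x)/2$. At the end, $\nu(S',S')\ge1/10$.
\end{proof}

The next lemma is a trace argument of the kind used for graphs of low threshold rank \cite{ABS10}.

\begin{lemma}[Counting]\label{lem:count}
Consider a walk with step $r$. Let $C_1,\dots,C_M\subseteq V$ be disjoint nonempty sets of total mass $\alpha$, each contained in a ball of radius $s$. For every $j\ge1$, some ball of radius $s+r$ has mass at least $\alpha/(j+M\lambda_{j+1}^2)$.
\end{lemma}
\begin{proof}
The functions $h_i=\one_{C_i}/\sqrt{\mu(C_i)}$ are orthonormal, so $\sum_i\|Ah_i\|_2^2\le j+M\lambda_{j+1}^2$. Each $Ah_i$ has mean $\sqrt{\mu(C_i)}$ and is supported in a ball $B_i$ of radius $s+r$. By Cauchy--Schwarz, $\|Ah_i\|_2^2\ge\mu(C_i)/\mu(B_i)$. Sum over $i$.
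\end{proof}

Applying this to singletons and a power of the walk gives
\begin{equation}\label{eq:general}
W_X(m)\le\lceil\log N/\log m\rceil .
\end{equation}
The mass $m^{-5}$ in Definition~\ref{def:W} improves automatically, as follows. This is the source of the near-linear dependence on $k$.

\begin{lemma}[Heavy balls]\label{lem:heavy}
Let $1\le j\le m$ and $t\ge1$ be integers, and let $W=W_X(m)$. If a walk with step $r$ has $\lambda_{j+1}\le m^{-1/t}$, then some ball of radius $6tWr$ has mass at least $1/(10j)$.
\end{lemma}
\begin{proof}
Pass to the $3t$th power, which has step $r'=3tr$ and $\lambda_{j+1}\le m^{-3}$. Start with $S=V$. While some ball of radius $Wr'$ meets $S$ in mass at least $m^{-5}/10$, cut this piece out of $S$. At most $10m^5$ pieces are cut.

Suppose $\mu(S)\ge4/5$ at the end. Lemma~\ref{lem:restrict} gives $S'\subseteq S$ whose restriction has $\lambda_{m+1}\le4m^{-3}\le1/m$. By Definition~\ref{def:W}, some ball of radius $Wr'$ has $\mu_{S'}$-mass at least $m^{-5}$. That ball meets $S$ in mass at least $m^{-5}/10$, a contradiction.

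So the pieces have total mass above $1/5$. By Lemma~\ref{lem:count}, some ball of radius $(W+1)r'$ has mass at least $\frac{1/5}{j+10/m}\ge\frac1{10j}$.
\end{proof}

\subsection{The privacy subroutine}

We access the data only through a standard one-bit randomizer in the style of \cite{DJW13}. Suppose agent $i$ holds a vector $b_i$ with $\|b_i\|\le1$. In $\IPO(p,\epsilon_0)$, public coins invite each agent independently with probability $p$ and draw independent standard Gaussian vectors $g_i$. An invited agent sends a sign $\sigma_i\in\{\pm1\}$ with mean $\tanh(\epsilon_0/2)\,\|b_i\|\,\mathrm{sign}\ip{g_i}{b_i}$. The server returns
\[
\hat b=\frac{\sqrt{\pi/2}}{p\tanh(\epsilon_0/2)}\sum_{i\text{ invited}}\sigma_ig_i .
\]

\begin{lemma}\label{lem:oracle}
Let $\epsilon_0\le1$. Each reply is $\epsilon_0$-differentially private. For every fixed vector $v$ and every $1\le\Lambda=O(pn)$, with probability $1-2e^{-\Lambda}$,
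\[
\Big|\Big\langle v,\hat b-\sum_ib_i\Big\rangle\Big|=O\Big(\frac{\|v\|}{\epsilon_0}\sqrt{\frac{n\Lambda}{p}}\Big).
\]
\end{lemma}
\begin{proof}
Each sign has probability between $(1-\tanh(\epsilon_0/2))/2$ and $(1+\tanh(\epsilon_0/2))/2$. The ratio of these numbers is $e^{\epsilon_0}$.

Let $Z_i$ be the contribution of agent $i$ to $\ip v{\hat b}$. Since $\Ex[g\,\mathrm{sign}\ip gb]=\sqrt{2/\pi}\,b/\|b\|$ for $b\neq0$, we have $\Ex Z_i=\ip v{b_i}$. The $Z_i$ are independent. Also $|\sigma_i\ip v{g_i}|=|\ip v{g_i}|$, so $\Ex|Z_i|^q\le p\,q!\,(C\|v\|/(p\epsilon_0))^q$ for all integers $q\ge2$ and an absolute constant $C$. Bernstein's inequality bounds the error by $O\big(\frac{\|v\|}{\epsilon_0}(\sqrt{n\Lambda/p}+\Lambda/p)\big)$, and the first term dominates.
\end{proof}

\section{LDP $k$-means with low additive error in any metric}\label{sec:alg}

This section proves Theorem~\ref{thm:upper}. Table~\ref{tab:notation} fixes the parameters. Since $k\le\sqrt m$ and $t\ge8$, we have $j=O(km^{2/t})=O(m^{3/4})$, and so $j\le m$.

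\begin{table}[ht]
\centering
\begin{tabular}{c|c}
Notation & Meaning\\ \hline
$t=\lceil8/a\rceil$, \ $\eta=m^{-1/t}$ & eigenvalue threshold\\
$\kappa=(\eta/40)^2$ & signal that an agent gives to a nearby center\\
$j=\lceil160k/\kappa\rceil$ & number of eigenfunctions behind a test\\
$R=12tW_X(m)$ & loss in the radius\\
$L=\lceil\log n\rceil$ & number of scales, and of phases per scale\\
$T=L^2\lceil4\log N\rceil$ & upper bound on the number of tests\\
$Q=10L$ & maximum number of tests answered by one agent
\end{tabular}
\caption{Summary of notation used in Algorithm~\ref{alg:main}}\label{tab:notation}
\end{table}

\subsection{Pseudo-code and algorithm description}

\begin{algorithm}[ht]
\caption{LDP clustering in a finite metric space}\label{alg:main}
\tcc{Step 1: Candidate center allocation}
$\List\leftarrow\{\text{an arbitrary point of }X\}$\\
\For{$l=1,\dots,L$}{
 $r\leftarrow2^{-l}/(R+1)$\\
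 \For{each of $L$ phases}{
  Agents with $\rho(x_i,\List)>2^{-l}$ at this moment are \emph{active} for the whole phase\\
  $U\leftarrow X$\\
  \While{$U\ne\emptyset$}{
   \eIf{some $s\in X$ has $|B(s,Rr)\cap U|\ge|U|/(200j)$}{
    $\List\leftarrow\List\cup\{s\}$, \ $U\leftarrow U\setminus B(s,Rr)$
   }{
    Take $G\subseteq U$ and vectors $(v_c)_{c\in U}$, $(b_x)_{x\in X}$ from Lemma~\ref{lem:kernel}\\
    $\hat b\leftarrow\IPO(1/T,\epsilon/(2Q))$ on $b_{x_i}$ for active agents and $0$ for the others\\
    Delete from $U$ the $\lceil|G|/2\rceil$ points $c\in G$ with the smallest $\ip{v_c}{\hat b}$
   }
  }
 }
}
\tcc{Step 2: Selection of $k$ centers}
$\hat b\leftarrow\IPO(1,\epsilon/2)$ on the basis vectors $e_{s_i}\in\R^{\List}$, where $s_i\in\List$ is nearest to $x_i$\\
\KwRet{a nonempty $S\subseteq\List$ with $|S|\le k$ that minimizes $\sum_{s\in\List}\hat b_s\,\rho(s,S)^z$}
\end{algorithm}

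\paragraph{Step 1 - Candidate center allocation:} At each scale, the algorithm repeatedly searches for centers that serve many agents not yet covered by the list $\List$. We call the second branch of the inner loop a \emph{test}. An agent that has answered $Q$ tests ignores further invitations to tests.

\paragraph{Step 2 - Selection of $k$ centers:} Each agent privately reports its nearest candidate. The server minimizes an unbiased estimate of the cost of the resulting proxy data set.

\subsection{Technical discussion}

\paragraph{Kernels in place of buckets:} An LSH bucket gives a high count to a true center and a low count to a typical point. Any nonnegative kernel $\ip{v_c}{b_x}$ with bounded vectors can play this role, since sums of such a kernel can be estimated privately. We build one from eigenfunctions. Squaring their inner product makes it nonnegative, so that different clusters cannot cancel each other. Powers of inner products are used similarly for correlation search in \cite{Val15}.

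\paragraph{The $n^{1/2+a}$ barrier:} A typical point of $U$ has score about $n/j$. To detect clusters of size $\sqrt n$ in one pass, $j$ would have to be polynomial in $n$. This is the barrier identified in \cite{CJN21}. We avoid it by letting only uncovered agents contribute. A phase need only find the clusters that hold a $1/(2k)$ fraction of these agents, and so $j$ does not depend on $n$.

\subsection{Formal cost and privacy analysis}

\paragraph{Proof outline:} Lemma~\ref{lem:kernel} constructs the tests. Lemma~\ref{lem:phase} shows that each phase makes progress, and Lemma~\ref{lem:list} bounds the cost of the list. We then analyze Step 2.

\begin{lemma}[Tests exist]\label{lem:kernel}
Let $U\subseteq X$ be nonempty, and suppose every ball of radius $Rr$ contains fewer than $|U|/(200j)$ points of $U$. Then there are vectors $(v_c)_{c\in U}$ and $(b_x)_{x\in X}$ of norm at most $1$, and a set $G\subseteq U$ with $|G|\ge|U|/2$, such that $K(c,x)=\ip{v_c}{b_x}$ satisfies:
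\begin{enumerate}
\item $K(c,x)\ge0$ for all $c$ and $x$;
\item $\frac1{|U|}\sum_{c\in U}K(c,x)\le10/j$ for all $x$;
\item $K(c,x)\ge\kappa$ whenever $c\in G$ and $\rho(c,x)\le r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal K$ be the set of matrices that have such a factorization and satisfy properties 1 and 2. It is convex, by taking direct sums. It is compact, since the vectors may be taken in $\R^{2N}$. Let $\mathcal P$ be the set of distributions on $\{(c,x)\in U\times X:\rho(c,x)\le r\}$ whose first marginal is at most $2/|U|$ everywhere.

We will show that for every $\omega\in\mathcal P$ some $K\in\mathcal K$ has $\Ex_\omega K\ge\kappa$. By the minimax theorem, a single $K$ then works for all $\omega$. Call $c$ bad if $K(c,x)<\kappa$ for some $x\in B(c,r)$. If at least half of $U$ were bad, a uniformly random bad point together with its witness would give an $\omega\in\mathcal P$ with $\Ex_\omega K<\kappa$. So we can take $G$ to be the set of points that are not bad.

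Fix $\omega$, with marginals $\mu$ and $\omega_X$. On the support $V$ of $\mu$, define
\[
\nu(c,c')=\sum_{x:\,\omega_X(x)>0}\frac{\omega(c,x)\,\omega(c',x)}{\omega_X(x)} .
\]
This is a walk with step $2r$ and masses $\mu$.

\emph{Every large set carries $j$ large eigenvalues.} Let $\mu(S)\ge4/5$, and take $S'\subseteq S$ from Lemma~\ref{lem:restrict}. Then $\mu_{S'}\le20/|U|$, so every ball of radius $Rr=6tW_X(m)\cdot2r$ has $\mu_{S'}$-mass below $1/(10j)$. Lemma~\ref{lem:heavy} gives $\lambda_{j+1}(\nu_{S'})>\eta$. By Lemma~\ref{lem:restrict}, there is an orthogonal projection $P_S$ of rank $j$, onto functions supported on $S$, with $\tr(AP_S)\ge j\eta/4$.

\emph{A bounded embedding.} Let $V_1=\{c:\mu(c)\ge1/(10|U|)\}$, so that $\mu(V_1)\ge9/10$. Consider positive semidefinite kernels $F$ on $V$, acting by $Fh(c)=\sum_{c'}\mu(c')F(c,c')h(c')$, that satisfy
\[
F(c,c)\le\one_{V_1}(c),\qquad\|F\|_{\rm op}\le\frac{\tr F}{j},\qquad\tr(AF)\ge\frac\eta4\tr F .
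\]
They form a compact set containing $0$. Take one of maximum trace, and let $S=\{c\in V_1:F(c,c)<1\}$. If $\mu(S)\ge4/5$, then $F+\zeta P_S$ satisfies all three conditions for small $\zeta>0$ and has larger trace. Hence $\mu(S)<4/5$, and $\tr F=\Ex_\mu F(c,c)\in[1/10,1]$.

Write $F(c,c')=\ip{u(c)}{u(c')}$, and set $u=0$ outside $V$. Then $\|u(c)\|\le1$, and $u$ vanishes outside $V_1$. Moreover $\ip u{Au}=\tr(AF)\ge\eta/40$, and $\Ex_\mu\ip{u(c)}{y}^2\le\|y\|^2/j$ for every vector $y$.

\emph{The kernel.} Let $\bar u(x)=\Ex_\omega[u(c)\mid x]$, with $\bar u(x)=0$ if $\omega_X(x)=0$. Put
\[
K(c,x)=\ip{u(c)}{\bar u(x)}^2=\ip{u(c)^{\otimes2}}{\bar u(x)^{\otimes2}} .
\]
Property 1 is clear. Property 2 holds because $1/|U|\le10\mu(c)$ wherever $u(c)\ne0$. Finally,
\[
\Ex_\omega K\ge\big(\Ex_\omega\ip{u(c)}{\bar u(x)}\big)^2=\ip u{Au}^2\ge\kappa .\qedhere
\]
\end{proof}

A test multiplies $|U|$ by at most $3/4$, and an addition to $\List$ multiplies it by at most $1-1/(200j)$. So there are at most $T$ tests in total, and
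\begin{equation}\label{eq:listsize}
|\List|=O(j\log N\log^2n).
\end{equation}

We may assume that the additive error claimed in Theorem~\ref{thm:upper} is less than $n$, since otherwise any output will do. Then $n$ exceeds any desired constant. Also $k\log n$, $T\log n$ and $j$ are all $O(n)$.

The probability that some agent is invited to more than $Q$ tests is at most $n/Q!=O(n^{-2})$. We therefore analyze accuracy as if there were no cap on the number of answers.

Fix an optimal solution $S_{\OPT}$. In a test, the \emph{score} of $c\in G$ is $\sum_{i\text{ active}}K(c,x_i)$. Condition on the past and apply Lemma~\ref{lem:oracle} with $\Lambda=6\ln n$. The estimate $\ip{v_c}{\hat b}$ is within
\[
\Delta=O\big(\sqrt{n\log N}\,\log^{2.5}n/\epsilon\big)
\]
of the score, except with probability $2n^{-6}$. Call $c$ \emph{accurate} in this case. By Markov's inequality and a union bound, the following holds with probability $1-O(n^{-2})$: in every test, all points of $G\cap S_{\OPT}$ and at least three quarters of $G$ are accurate. We assume this event from now on.

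\begin{lemma}[Progress]\label{lem:phase}
Let $n_{\rm far}(r)$ be the number of agents with $\rho(x_i,S_{\OPT})>r$. If a phase at scale $l$ has $n'$ active agents, then at its end at most $n_{\rm far}(r)+n'/2+2k\Delta/\kappa$ agents have $\rho(x_i,\List)>2^{-l}$.
\end{lemma}
\begin{proof}
Call $c\in S_{\OPT}$ \emph{large} if $B(c,r)$ contains more than $n'/(2k)+2\Delta/\kappa$ active agents. We claim that no test deletes a large $c$. Suppose $c\in G$. By properties 1 and 3 of Lemma~\ref{lem:kernel}, its estimate exceeds $\kappa n'/(2k)+\Delta$.

By properties 1 and 2, the average score over $G$ is at most $20n'/j$. So at least three quarters of $G$ have score at most $80n'/j\le\kappa n'/(2k)$. At least half of $G$ have such a score and are also accurate. All of these have smaller estimates than $c$, which proves the claim.

Since $U$ ends empty, each large $c$ lies in $B(s,Rr)$ for some $s\in\List$. All agents in $B(c,r)$ are then within $(R+1)r=2^{-l}$ of $\List$. An agent that remains uncovered is active, and is either far from $S_{\OPT}$ or within $r$ of an optimal center that is not large.
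\end{proof}

\begin{lemma}[Bi-criteria solution]\label{lem:list}
$f_D(\List)=O(R^z)\,\OPT+O(k\Delta/\kappa)$.
\end{lemma}
\begin{proof}
Let $r_l=2^{-l}/(R+1)$, and let $n_l$ count the agents farther than $2^{-l}$ from the final list. Applying Lemma~\ref{lem:phase} to the $L$ phases at scale $l$ gives $n_l\le1+2n_{\rm far}(r_l)+4k\Delta/\kappa$. Since $\diam X\le1$,
\[
f_D(\List)\le1+\sum_{l=1}^L2^{-(l-1)z}n_l=O(R^z)\sum_{l=1}^Lr_l^z\,n_{\rm far}(r_l)+O(k\Delta/\kappa).
\]
Agent $i$ contributes a geometric series to the last sum, with total at most $2\rho(x_i,S_{\OPT})^z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
\emph{Privacy.} The invitations are public. Each agent answers at most $Q$ tests with parameter $\epsilon/(2Q)$, and one final query with parameter $\epsilon/2$. By composition, the protocol is $\epsilon$-LDP.

\emph{Cost.} Let $D^*=(s_1,\dots,s_n)$ be the proxy data set. For fixed $S$, the vector $(\rho(s,S)^z)_{s\in\List}$ has norm at most $\sqrt{|\List|}$. There are $n^{O(k)}$ choices of $S$. Apply Lemma~\ref{lem:oracle} with $\Lambda=O(k\log n)$ and use \eqref{eq:listsize}. With probability $1-n^{-2}$, Step 2 estimates every $f_{D^*}(S)$ to within
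\[
\Delta'=O\big(\sqrt{|\List|\,nk\log n}/\epsilon\big)=O\big(km^{1/t}\sqrt{n\log N}\,\log^{1.5}n/\epsilon\big).
\]

Let $S^\circ$ contain the nearest point of $\List$ to each optimal center. For $s\in\List$ we have $\rho(s,S^\circ)\le2\rho(s,S_{\OPT})$. By the triangle inequality, $f_{D^*}(S^\circ)=O(f_D(\List)+\OPT)$. The output $S$ therefore satisfies
\[
f_D(S)=O\big(f_D(\List)+f_{D^*}(S)\big)=O\big(f_D(\List)+\OPT+\Delta'\big).
\]
Now apply Lemma~\ref{lem:list}, with $R=O(W_X(m)/a)$ and $1/\kappa=O(m^a)$.
\end{proof}

\section{A matching lower bound}\label{sec:lower}

\subsection{Technical discussion}

Take a walk that has few large eigenvalues and no heavy ball. We hide cluster centers among its vertices, and each agent takes one step from a hidden center. The step suppresses all information about the centers, except their averages against the top eigenfunctions. We remove that information too, by choosing the centers and their weights so that these averages are always the same. This is moment matching, as in statistical query lower bounds \cite{DKS17}, with eigenfunctions in place of polynomials. Matching $j$ averages needs only $j$ centers.

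\subsection{Indistinguishability under full interaction}

Write $\Pi(P)$ for the transcript law when the agents' points are drawn independently from $P$. Write $Pf=\Ex_{x\sim P}f(x)$.

\begin{lemma}\label{lem:indist}
Let $P_0$ be a distribution on $Y$ and let $P$ be a random distribution on $Y$. Suppose $\Ex(Pf-P_0f)^2\le\sigma^2$ for every fixed $f:Y\to[-1,1]$. Then every $(\epsilon,\delta)$-LDP protocol satisfies
\[
\Ex\,d_{\rm TV}(\Pi(P),\Pi(P_0))\le\sqrt{64n\epsilon^2\sigma^2+32n\delta}.
\]
\end{lemma}
\begin{proof}
For $I\subseteq[n]$, let $\Pi_I$ be the transcript law when the agents in $I$ draw from $P$ and the others draw from $P_0$. Let $H(I)=\sum_\pi\big(\sqrt{\Pi_I(\pi)}-\sqrt{\Pi_\emptyset(\pi)}\big)^2$. The total variation distance is at most $\sqrt{H([n])}$. By Jayram's inequality (Lemma~\ref{lem:jayram}), $H([n])\le4\sum_iH(\{i\})$. So it suffices to prove $\Ex H(\{i\})\le16\epsilon^2\sigma^2+8\delta$.

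Let $\Pi^x$ be the transcript law when agent $i$ holds $x$ and the others draw from $P_0$. By privacy and averaging, $\Pi^x$ and $\Pi_\emptyset$ satisfy the $(\epsilon,\delta)$ inequality in both directions. Clipping their ratio to $[e^{-\epsilon},e^\epsilon]$ gives
\[
\Pi^x(\pi)=\Pi_\emptyset(\pi)(1+f_\pi(x))+e_x(\pi),\qquad|f_\pi(x)|\le2\epsilon,\qquad\sum_\pi|e_x(\pi)|\le2\delta .
\]
The functions $f_\pi$ do not depend on $P$. Averaging against $P-P_0$ yields
\[
\Pi_{\{i\}}(\pi)-\Pi_\emptyset(\pi)=\Pi_\emptyset(\pi)\,(Pf_\pi-P_0f_\pi)+e(\pi),\qquad\sum_\pi|e(\pi)|\le4\delta .
\]
If $p,q\ge0$ and $p-q=qy+e$, then $(\sqrt p-\sqrt q)^2\le4qy^2+2|e|$. Indeed, use the bound $(p-q)^2/q$ when $|qy|>|e|$, and the bound $|p-q|$ otherwise. Sum over $\pi$ and use $\Ex(Pf_\pi-P_0f_\pi)^2\le4\epsilon^2\sigma^2$.
\end{proof}

\subsection{Hard instances from walks}

\begin{lemma}\label{lem:hard}
Consider a walk on $V$ with step $s$ and $\lambda_{j+1}\le\lambda$, where $1\le j<k$ and $\lambda>0$. Let $V_1\subseteq V$ have mass $\alpha>0$, and let $Y=\{y\in V:\rho(y,V_1)\le s\}$. Suppose that every ball of radius $Rs$ has mass at most $\alpha/(100k)$, where $R\ge10\gamma^{1/z}$. Put
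\[
q=\Big\lfloor\frac{k-1}j\Big\rfloor,\qquad n_0=\min\Big\{n,\ \frac{q\sqrt{\alpha n}}{10^3\lambda\epsilon}\Big\}.
\]
If $n_0\ge10^4k$ and $\delta\le10^{-6}/n$, then every $(\epsilon,\delta)$-LDP protocol with ratio $\gamma$ on $Y$ has additive error at least $n_0(Rs)^z/5$.
\end{lemma}
\begin{proof}
\emph{The instance.} Let $\mu_1$ be $\mu$ conditioned on $V_1$. Consider the polytope of distributions $w$ on $V_1$ with $w\phi_i=\mu_1\phi_i$ for all $i\le j$. Since $\phi_1=1$, it is defined by nonnegativity and $j$ equations. So each of its vertices is supported on at most $j$ points. The polytope contains $\mu_1$, so there is a random vertex $w$ with $\Ex w=\mu_1$.

Draw $q$ independent copies $w_1,\dots,w_q$, and let $\bar w$ be their average. Fix $x_0\in V_1$ and put $p=n_0/n$. Independently, each agent holds $x_0$ with probability $1-p$. Otherwise it draws a \emph{start} $c\sim\bar w$ and holds the result of one step of the walk from $c$. Call this distribution $P$.

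\emph{The protocol misses the starts.} Fix $i$ and condition on all $w_{i'}$ with $i'\ne i$. Define $P_0$ like $P$, but with $w_i$ replaced by $\mu_1$. Let $|f|\le1$, extended by zero to $V$. Let $g$ be the component of $Af$ orthogonal to $\phi_1,\dots,\phi_j$, so that $\|g\|_2\le\lambda$. By the matching equations,
\[
Pf-P_0f=\frac pq\,(w_ig-\mu_1g).
\]
Since $\Ex[w_ig]=\mu_1g$, the second moment of $w_ig-\mu_1g$ is at most $\Ex[w_i(g^2)]=\mu_1(g^2)\le\lambda^2/\alpha$. So Lemma~\ref{lem:indist} applies with $n\epsilon^2\sigma^2\le10^{-6}$. It bounds the expected total variation distance by $1/100$.

Let $Z$ be the set of points within distance $Rs$ of the output. Under $P_0$, the output is independent of $w_i$, so $\Ex\,w_i(Z)=\Ex\,\mu_1(Z)\le1/100$. Under $P$ we therefore have $\Ex\,w_i(Z)\le1/50$. This holds for each $i$, and Markov's inequality gives $\Pr[\bar w(Z)>1/4]\le0.08$.

\emph{The cost.} Let $n_c$ be the number of agents with start $c$. As $\bar w$ has fewer than $k$ atoms,
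\[
\Ex\sum_c|n_c-n_0\bar w(c)|\le\sqrt{kn_0}\le n_0/100 .
\]
So this sum exceeds $n_0/4$ with probability at most $0.04$. With probability at least $0.88$, then, at least $n_0/2$ agents start outside $Z$, and at most $5n_0/4$ agents have a start at all.

In this event the output costs at least $\frac{n_0}2((R-1)s)^z$. The atoms of $\bar w$ together with $x_0$ form a solution with at most $k$ centers, so $\OPT\le\frac54n_0s^z$. With positive probability the guarantee of the protocol holds as well. Since $R-1\ge0.9R$ and $(R-1)^z\ge9\gamma$,
\[
E\ge n_0s^z\Big(\frac{(R-1)^z}2-\frac{5\gamma}4\Big)\ge\frac{n_0((R-1)s)^z}4\ge\frac{n_0(Rs)^z}5 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $t=B+4$ and $R=10\gamma^{1/z}$, and suppose that $W_X(m)>Rt$. Then some walk, with step $r$ and $\lambda_{m+1}\le1/m$, gives mass below $m^{-5}$ to every ball of radius $Rtr$.

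Apply Lemma~\ref{lem:count} to its $m$th power and to the singletons, of which there are at most $N\le2^m$. This gives a set $V_1$ of mass $\alpha\ge1/(m+1)$ inside a ball of radius $mr$.

Now apply Lemma~\ref{lem:hard} to the $t$th power, with $s=tr$, $j=m$ and $\lambda=m^{-t}$. The condition on balls holds because $k\le m^3$. Since $n\ge m^{2t}/\epsilon^2$, we have $n_0\ge m^{t-1}\sqrt n/\epsilon\ge10^4k$. Also $\diam Y\le2(m+t)r\le mRs$. So the additive error on $Y$ is at least
\[
\frac{m^{t-3}}{5}\cdot\frac{\diam(Y)^z\sqrt n}{\epsilon}>m^B\cdot\frac{\diam(Y)^z\sqrt n}{\epsilon},
\]
contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:boost}]
Let $m=\max\{m_0,k^2,\lceil\log N\rceil\}$. For $m+1$ clusters, the assumed error is at most $m^{3B}\diam(Y)^z\sqrt n$. Theorem~\ref{thm:lower}, applied with a large enough number of agents, gives $W_X(m)=O(B\gamma^{1/z})$. Apply Theorem~\ref{thm:upper} with $a/2$ in place of $a$.
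\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
For part 1 we may assume $k\le N$. Take $m=\max\{m_0,N^2\}$, so that $W_X(m)=1$ by \eqref{eq:general}. Apply Theorem~\ref{thm:upper} with $a=\Theta(\gamma^{-1/z})$.

For part 2, take a family of $3$-regular expanders \cite{HLW06}, with the shortest path metric scaled to diameter $1$. The diameter is $\Theta(\log N)$ hops, and the lazy random walk has $\lambda_2\le1-\Omega(1)$. A ball of $h=\frac14\log N$ hops has mass at most $3N^{-3/4}\le1/(100k)$.

Apply Lemma~\ref{lem:hard} to the $t$th power of the lazy walk, where $t=\lfloor h/(10\gamma^{1/z})\rfloor\ge1$. Take $V_1=X$, $j=1$ and $R=h/t$. Then $q=k-1$, $Rs=\Omega(1)$ and $\lambda=N^{-\Omega(\gamma^{-1/z})}$. The condition $n_0\ge10^4k$ follows from $n\ge Ck$.
\end{proof}

\section{LDP $k$-means in every normed space}\label{sec:norm}

\subsection{Technical discussion}

Let $A$ be the operator of a walk with step $r$ in a normed space, and let $f(x)=x-\Ex_\mu x$. We have $\|f-A^tf\|\le tr$ at every point. So if $A^t$ halves the average norm of $f$, the walk is concentrated in a ball of radius $O(tr)$. A spectral gap and John's theorem give this for $t=O(\log d)$.

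We do better by first passing to a densest restriction, which we call a \emph{core}. Maximizing a density to obtain expansion is a method of Koml\'os and Szemer\'edi \cite{KS96}, and our objective resembles that of Tomon \cite{Tom24}. In a core, each step of the walk raises the mass of a small exceptional set to a power greater than $1$. So the mass falls to $1/\mathrm{poly}(m)$ in $O(\log\log m)$ steps, as in mixing bounds from hypercontractivity \cite{DS96}. We then compare this with the bound on the number of large eigenvalues, using a high power of an inner product.

\subsection{Cores}

\begin{definition}
A walk is an \emph{$m$-core} if $\lambda_2\le1-1/162$, $\lambda_{m+1}\le m^{-10}$, and every $T\subseteq V$ satisfies
\begin{equation}\label{eq:sse}
\nu(T,T)\le\big(3\sqrt{\mu(T)}+m^{-10}\big)\,\mu(T).
\end{equation}
\end{definition}

\begin{lemma}[Cores exist]\label{lem:core}
If $\lambda_{m+1}\le m^{-12}$, there is a set $S$ with $\mu(S)\ge1/(16m^2)$ such that $\nu_S$ is an $m$-core and $\mu_S(x)\ge\mu(x)/(2\mu(S))$ for all $x\in S$.
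\end{lemma}
\begin{proof}
Put $\lambda=m^{-12}$ and $V_0=\{x:\sum_{i\le m}\phi_i(x)^2\le2m\}$. By Markov's inequality, $\mu(V_0)\ge1/2$. Expanding $\nu(T,T)=\ip{\one_T}{A\one_T}$ in eigenfunctions gives, for $T\subseteq V_0$,
\begin{equation}\label{eq:twosided}
\mu(T)^2\le\nu(T,T)\le2m\,\mu(T)^2+\lambda\mu(T).
\end{equation}
Choose a nonempty $S\subseteq V_0$ that maximizes
\[
\sigma=\frac{\nu(S,S)-\lambda\mu(S)}{\mu(S)^{3/2}} .
\]
Comparing with $V_0$ shows that $\sigma\ge1/2$. By \eqref{eq:twosided}, $\sigma\le2m\sqrt{\mu(S)}$. Hence $\mu(S)\ge1/(16m^2)$, and $\nu(S,S)/\mu(S)\ge\sigma\sqrt{\mu(S)}\ge1/(8m)$.

Let $\tau=\lambda\mu(S)/\nu(S,S)\le8m\lambda$. For $T\subseteq S$ write $\alpha=\mu(T)/\mu(S)$ and $T'=S\setminus T$. Maximality gives $\nu(T,T)\le\sigma\mu(T)^{3/2}+\lambda\mu(T)$, with equality for $T=S$. Dividing by $\nu(S,S)$,
\begin{equation}\label{eq:max}
\nu_S(T,T)\le(1-\tau)\alpha^{3/2}+\tau\alpha\le\alpha .
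\end{equation}

\emph{Masses.} Applying \eqref{eq:max} to $T'$ gives $1-\alpha\ge\nu_S(T',T')\ge1-2\mu_S(T)$. So $\mu_S(T)\ge\alpha/2$, which is the claimed bound on masses. Substituting $\alpha\le2\mu_S(T)$ in \eqref{eq:max} proves \eqref{eq:sse} for $\nu_S$. For a single point, the bound on masses gives $\nu(x,S)\ge\mu(x)/(16m)$. So $\lambda_{m+1}(\nu_S)\le16m\lambda\le m^{-10}$ by Lemma~\ref{lem:restrict}.

\emph{Spectral gap.} In any cut, name the sides so that $\alpha\le1/2$. By \eqref{eq:max} for both sides,
\[
2\nu_S(T,T')\ge(1-\tau)\big(1-\alpha^{3/2}-(1-\alpha)^{3/2}\big)\ge(1-\tau)(\alpha-\alpha^{3/2})\ge\alpha/4 .
\]
Thus $\mu_S(T)=\nu_S(T,T)+\nu_S(T,T')\le9\nu_S(T,T')$, and the conductance is at least $1/9$. Cheeger's inequality \cite{SJ89} says that $1-\lambda_2$ is at least half the square of the conductance. Hence $1-\lambda_2\ge1/162$.
\end{proof}

\begin{lemma}[Small supports]\label{lem:support}
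In an $m$-core, if $h$ is supported on a set of mass at most $p$, then
\[
\|Ah\|_2^2\le\ip h{Ah}\le2\sqrt\beta\,\|h\|_2^2,\qquad\text{where }\beta=3\sqrt p+m^{-10}.
\]
\end{lemma}
\begin{proof}
The first inequality holds because $0\preceq A\preceq I$. By \eqref{eq:sse}, every nonempty subset $T$ of the support contains a point $x$ with $\nu(x,T)\le\beta\mu(x)$. So the support can be ordered as $x_1,x_2,\dots$ with $\sum_{l\ge i}\nu(x_i,x_l)\le\beta\mu(x_i)$ for all $i$. By Cauchy--Schwarz,
\[
\ip h{Ah}\le2\sum_{i\le l}\nu(x_i,x_l)\,|h(x_i)|\,|h(x_l)|\le2\big(\beta\|h\|_2^2\big)^{1/2}\big(\|h\|_2^2\big)^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}[Tails]\label{lem:tail}
In an $m$-core, let $0<s\le2^{-8}$ and $2\le M\le m$. There is an integer $0\le i\le\lceil\log_{9/8}\log M\rceil$ such that every $h$ with $|h|\le1$ and $\|h\|_2\le s^5$ satisfies $\mu(|A^ih|>3s)\le M^{-8}$.
\end{lemma}
\begin{proof}
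Let $s_0=s$ and $s_{i+1}=s_i^{9/8}\le s_i/2$. Let $\theta_i=s+s_0+\dots+s_{i-1}\le3s$ and $T_i=\{|A^ih|>\theta_i\}$. Chebyshev's inequality gives $\mu(T_0)\le s_0^8$.

Suppose that $\mu(T_i)\le s_i^8$ and $s_i>1/M$. By \eqref{eq:sse},
\[
\|A\one_{T_i}\|_2^2\le\nu(T_i,T_i)\le4s_i^{12}.
\]
Since $|A^{i+1}h|\le\theta_i+A\one_{T_i}$, we get
\[
\mu(T_{i+1})\le\mu(A\one_{T_i}>s_i)\le4s_i^{10}\le s_{i+1}^8 .
\]
Stop at the first $i$ with $s_i\le1/M$. This index does not depend on $h$, and it obeys the stated bound because $\log(1/s_i)\ge(9/8)^i$.
\end{proof}

\subsection{Eigenvalue decay}

\begin{proposition}\label{prop:decay}
Let $\ell=1+\lceil\log_{9/8}\log m\rceil$. In an $m$-core, $\lambda_J\le16\,J^{-1/(100\ell)}$ for all $J\le m$.
\end{proposition}
\begin{proof}
Put $\eta=\lambda_J$. The claim is immediate if $J<2^{80}$ or $\eta<1/m$, so assume neither holds.

\emph{A bounded embedding.} Let $\Phi=(\phi_1,\dots,\phi_J)/\sqrt J$. Then $\|\Phi\|_2=1$ and $\|A^{1/2}\Phi\|_2\ge\sqrt\eta$. Let $H=256/\eta^2$. The set $T=\{x:\|\Phi(x)\|>H\}$ has mass at most $H^{-2}$. Apply Lemma~\ref{lem:support} to each coordinate of $\Phi\one_T$, with $\beta=3/H+m^{-10}\le\eta^2/64$. This gives $\|A^{1/2}(\Phi\one_T)\|_2\le\sqrt\eta/2$.

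Let $u=\Phi\one_{V\setminus T}/H$. By the triangle inequality and the orthonormality of the $\phi_i$,
\[
\|u(x)\|\le1,\qquad\ip u{Au}\ge\xi:=\frac{\eta^5}{2^{18}},\qquad\Ex_\mu\ip y{u(x)}^2\le\frac{\|y\|^2}J\quad\text{for all }y .
\]

\emph{A kernel with light tails.} Let $s=J^{-1/10}\le2^{-8}$, and take $i\le\ell-1$ from Lemma~\ref{lem:tail} with $M=m$. Define $K(x,y)=\ip{u(x)}{(A^iu)(y)}$, so that $|K|\le1$. For each $x$, the lemma applies to the function $\ip{u(x)}{u(\cdot)}$. Hence
\begin{equation}\label{eq:Ktail}
(\mu\otimes\mu)\big(|K|>3s\big)\le m^{-8}.
\end{equation}
The spectral measure of $u$ with respect to $A$ has total mass at most $1$. Jensen's inequality therefore gives
\begin{equation}\label{eq:Kedge}
\Ex_\nu K=\ip u{A^{i+1}u}\ge\ip u{Au}^{i+1}\ge\xi^\ell .
\end{equation}

\emph{A high power of the kernel.} Let $\theta=\sqrt{3s}\in[m^{-1/20},1)$. We claim that $\Ex_\nu K\le\theta$. Suppose not. Let $q$ be the least even integer with $\theta^q\le1/m$. Then $\theta^q\ge m^{-2}$, and $\Ex_\nu K^q\ge\theta^q$ by Jensen's inequality.

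Write $K^q(x,y)=\ip{F(x)}{G(y)}$, where $F=u^{\otimes q}$ and $G=(A^iu)^{\otimes q}$ take values in the unit ball. Expanding in eigenfunctions,
\[
\Ex_\nu K^q=\ip F{AG}\le\sum_{b\le m}\big|\ip{K^q}{\phi_b\otimes\phi_b}_{\mu\otimes\mu}\big|+\lambda_{m+1}\|F\|_2\|G\|_2 .
\]
By Cauchy--Schwarz and Bessel's inequality, the sum is at most $\sqrt m\,\|K^q\|_{L_2(\mu\otimes\mu)}$. By \eqref{eq:Ktail}, this norm is at most $\theta^{2q}+m^{-4}$. Thus
\[
\theta^q\le m^{-1/2}\theta^q+m^{-7/2}+m^{-10},
\]
which contradicts $\theta^q\ge m^{-2}$.

Combining the claim with \eqref{eq:Kedge} gives $(\eta^5/2^{18})^\ell\le\sqrt3\,J^{-1/20}$. The stated bound follows.
\end{proof}

\subsection{Cost analysis}

\begin{theorem}\label{thm:Wnorm}
Let $X$ be a finite subset of a $d$-dimensional normed space, and let $m\ge m_0$. Then
\[
W_X(m)=O\Big(\log\log m+\frac{\log d}{\log m}\Big).
\]
If the norm is $\ell_p$ and $m\ge\min\{d,8^p\}$, then $W_X(m)=O(\log2p)$.
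\end{theorem}
\begin{proof}
Take a walk with step $r$ and $\lambda_{m+1}\le1/m$. Apply Lemma~\ref{lem:core} to its $12$th power. This gives an $m$-core on a set $S$, with step $r'=12r$.

Suppose a ball has mass at least $3/4$ in the core. Its complement in $S$ then holds at most half of the original mass of $S$. So the ball has original mass at least $1/(32m^2)\ge m^{-5}$. It therefore suffices to find such a ball, of the claimed radius. Its center may be any point of the normed space, since recentering at a point of $S$ only doubles the radius.

From now on, $A$ and $\mu$ refer to the core. Let $f(x)=x-\Ex_\mu x$. For a vector-valued $g$, let $[g]_q=(\Ex_\mu\|g\|^q)^{1/q}$. We have $\|f-A^tf\|\le tr'$ pointwise. So if
\begin{equation}\label{eq:halve}
[A^tf]_q\le\tfrac12[f]_q\quad\text{for some }q\ge2,
\end{equation}
then $[f]_q\le2tr'$. By Markov's inequality, the ball of radius $4tr'$ about the mean then has mass at least $3/4$.

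\emph{General norms.} By Proposition~\ref{prop:decay} and the spectral gap, for $t\ge200\ell$ we have
\[
\sum_{J=2}^m\lambda_J^t\le(1-1/162)^{t-200\ell}\,16^{200\ell}\sum_{J\ge2}J^{-2}.
\]
This is at most $1/4$ once $t\ge C\log\log m$, for an absolute constant $C$. Write
\[
A^tf=\sum_{J=2}^m\lambda_J^t\,\phi_J\,\Ex[\phi_Jf]+f',
\]
where $f'$ collects the eigenfunctions beyond the $m$th. Since $\|\Ex[\phi_Jf]\|\le[f]_2$, the sum contributes at most $[f]_2/4$ to $[A^tf]_2$.

By John's theorem \cite{Joh48}, there is a Euclidean norm with $|x|\le\|x\|\le\sqrt d\,|x|$. Applying the bound $\lambda_{m+1}\le m^{-10}$ in this norm gives $[f']_2\le\sqrt d\,m^{-10t}[f]_2$. So \eqref{eq:halve} holds with $q=2$ and $t=O(\log\log m+\log d/\log m)$.

\emph{The norm $\ell_p$ with $1\le p\le2$.} Here $\|x-y\|_p^p$ is a squared Hilbert space distance \cite{Sch38}. The spectral gap gives
\[
\Ex_{\mu\otimes\mu}\|x-y\|_p^p\le162\,\Ex_\nu\|x-y\|_p^p\le162\,r'^p .
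\]
By averaging and Markov's inequality, some ball of radius $648r'$ has mass at least $3/4$.

\emph{The norm $\ell_p$ with $p>2$.} If $d\le m<8^p$, the general bound is already $O(\log2p)$. So let $m\ge8^p$. We show that for some $t=O(\log 2p)$, every scalar $h$ with mean zero and $\|h\|_p=1$ has $\|A^th\|_p\le1/2$. Summing $p$th powers over the coordinates then gives \eqref{eq:halve} with $q=p$.

Let $H=2^{20}$ and $h'=h\one_{|h|>H}$. The support of $h'$ has mass at most $H^{-p}$. By Jensen's inequality and Lemma~\ref{lem:support},
\[
\|Ah'\|_p^p\le\big\|A|h'|^{p/2}\big\|_2^2\le4H^{-p/4}\le16^{-p}.
\]
Hence $\|A^th'\|_p\le1/16$ for all $t\ge1$, and $|\Ex h'|\le1/16$.

The function $g=(h-h'+\Ex h')/(2H)$ has mean zero and $|g|\le1$. Let $s=2^{-26}$. By the spectral gap, $O(1)$ steps bring its $L_2$ norm below $s^5$. Now apply Lemma~\ref{lem:tail} with $M=8^p$. For some $t=O(\log2p)$ that does not depend on $h$, we get $\|A^tg\|_p\le3s+2^{-24}\le2^{-23}$. Therefore $\|A^th\|_p\le2H\cdot2^{-23}+1/8\le1/2$.
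\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Let $X$ be a $1/n$-net of the unit ball with $N\le(3n)^d$, and halve all distances. Each agent rounds its point to $X$. Rounding the data, and requiring the centers to lie in $X$, changes costs by at most a constant factor and an additive $O(1)$.

Let $m=\max\{m_0,(kd)^2\}$. By Theorem~\ref{thm:Wnorm}, $W_X(m)=O(\log\log(4kd))$, and $W_X(m)=O(\log2p)$ for $\ell_p$. Apply Theorem~\ref{thm:upper} with $a/2$ in place of $a$, using $\log N=O(d\log n)$. For fixed $p$, take $m=\max\{m_0,k^2,\lceil8^p\rceil\}$ instead.
\end{proof}

\appendix

\section{Jayram's inequality}

The following inequality is due to Jayram \cite{Jay09}. It was applied to distributed estimation in \cite{BGM16}. We include its short proof, in the notation of Lemma~\ref{lem:indist}.

\begin{lemma}\label{lem:jayram}
$H([n])\le4\sum_iH(\{i\})$.
\end{lemma}
\begin{proof}
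Add silent agents so that $n$ is a power of two, and let $v_I=\sqrt{\Pi_I}$. For disjoint $I$ and $J$, equation \eqref{eq:product} gives $\Pi_I\Pi_J=\Pi_{I\cup J}\Pi_\emptyset$ pointwise. Hence $H(I\cup J)=\|v_I-v_J\|^2$.

For a partition into $q$ blocks $I_1,\dots,I_q$, we have
\[
\sum_{b<b'}\|v_{I_b}-v_{I_{b'}}\|^2\le q\sum_b\|v_{I_b}-v_\emptyset\|^2 .
\]
A uniformly random perfect matching of the blocks contains each pair with probability $1/(q-1)$. So the blocks can be merged in pairs while $\sum_bH(I_b)$ grows by a factor of at most $q/(q-1)$. Start from singletons and repeat. The total factor is at most $\prod_{i\ge1}2^i/(2^i-1)<4$.
\end{proof}

\section{The additive error in normed spaces}

This is a direct-sum form of the heavy hitters lower bound of Bassily and Smith \cite{BS15}. We include it to calibrate Theorem~\ref{thm:norm}.

\begin{proposition}\label{prop:hh}
Let $k\ge2$, $d\ge C\log k$ and $n\ge Ck$, for a large constant $C$. On the unit ball of any $d$-dimensional norm, every $\epsilon$-LDP protocol with a finite ratio has additive error $\Omega(\min\{n,k\sqrt{dn}/\epsilon\})$.
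\end{proposition}
\begin{proof}
By a volume argument, the unit ball contains $2^d$ points at pairwise distance at least $1/2$. Draw $c_1,\dots,c_{k-1}$ from these points, independently and uniformly. Let $p=\min\{1/k,\sqrt{d/n}/(4\epsilon)\}$. Each agent independently holds $c_b$ with probability $p$ for each $b$, and holds the origin otherwise. Call this distribution $P$. Then $\OPT=0$.

Fix $b$, and obtain $P_0$ by replacing $c_b$ with the origin. By \eqref{eq:product},
\[
\frac{\Pi(P)(\pi)}{\Pi(P_0)(\pi)}=\prod_i(1+p\Delta_i),\qquad\Delta_i=\frac{q_i(\pi,c_b)-q_i(\pi,0)}{\Ex_{x\sim P_0}q_i(\pi,x)} .
\]
Privacy gives $|\Delta_i|\le2\epsilon$. For nonempty $I$, the expectation of $\prod_{i\in I}\Delta_i$ under $\Pi(P_0)$ is an alternating sum of the total masses of $2^{|I|}$ transcript laws, so it is zero. The second moment of the likelihood ratio is therefore at most
\[
\Ex\prod_i(1+2p\Delta_i+4p^2\epsilon^2)=(1+4p^2\epsilon^2)^n\le e^{d/4}.
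\]

Under $P_0$, the output is at distance less than $1/4$ from $c_b$ with probability at most $k2^{-d}$. By Cauchy--Schwarz, the probability under $P$ is at most $\sqrt{k2^{-d}e^{d/4}}\le1/100$. Since $pn\ge10^4$, the two applications of Markov's inequality in the proof of Lemma~\ref{lem:hard} carry over. With probability at least $0.88$, at least $(k-1)pn/2$ agents are at distance at least $1/4$ from the output.
\end{proof}

\end{document}
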